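\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\epsilon}
\begin{document}

\title[Scalar curvature]{Scalar curvature on noncollapsed Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study scalar curvature along noncollapsed Gromov-Hausdorff convergent sequences of closed manifolds whose Ricci curvature is only bounded below. On the regular set of the limit space, the limit of the scalar curvature measures depends only on the metric of that space, and it is the usual scalar curvature wherever the space is smooth. In particular the Einstein-Hilbert action is Gromov-Hausdorff continuous at every smooth manifold. We also show that both statements fail along cone singularities of codimension two, for every cone angle less than $2\pi$.
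\end{abstract}
\tableofcontents

\section{Introduction}
Fix $n\ge 3$, $K\in\R$ and $d>0$, and write $M(n,K,d)$ for the class of closed Riemannian $n$-manifolds with $\Ric\ge K(n-1)$ and diameter at most $d$. A Gromov-Hausdorff limit $X$ of a sequence $X_i\in M(n,K,d)$ is \textit{noncollapsed} if $H^n(X)>0$, where $H^n$ is the Hausdorff measure. Its \textit{regular set} $\mathcal R$ consists of the points at which every tangent cone is $\R^n$. By Cheeger-Colding \cite{cc1}, the volume measures converge to $H^n$, and $X\setminus\mathcal R$ has Hausdorff dimension at most $n-2$.

Honda proved in \cite{ho} that eigenvalues of Schr\"odinger operators and, under an Aubin type condition, generalized Yamabe constants are continuous along such sequences. These results apply to the conformal Laplacian when the scalar curvatures $s_{X_i}$ are assumed to converge weakly in $L^q$ for some $q>n/2$. The limit potential is then part of the data, and it is not read off from $X$. The subject of this paper is the scalar curvature itself, with no assumption beyond the lower Ricci bound.

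\subsection{The regular set}
We regard $s_{X_i}H^n$ as a signed measure and transport it to $X$ by Gromov-Hausdorff approximations.

\medskip\noindent
\textbf{Question 1.} Is the limit of $s_{X_i}H^n$ determined by $X$?
\medskip

Under a lower bound on the \textit{sectional} curvature, Petrunin \cite{pe} bounded the total scalar curvature, and Lebedeva-Petrunin \cite{lp} answered Question 1 affirmatively. Under a \textit{two-sided} Ricci bound, convergence of the Ricci tensor was proved in \cite{ho17}. For $C^0$-convergence of smooth metrics, lower scalar curvature bounds are preserved \cite{gr,ba}. Naber's survey \cite{na} contains conjectures on curvature integrals and their limits under a lower Ricci bound. To our knowledge Question 1 has been open in this setting, even for smooth $X$. Our main result answers it on the regular set.

\begin{theorem}\label{main}
Every noncollapsed limit $X$ carries a signed Radon measure $\mathbf s_X$, defined on an open set $U\supset\mathcal R$ and concentrated on $\mathcal R$, with the following properties. Let $X_i\in M(n,K,d)$ be any sequence converging to $X$.
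\begin{enumerate}
\item The measures $|s_{X_i}|H^n$ are locally uniformly bounded on $U$.
\item Every weak subsequential limit of $s_{X_i}H^n$ on $U$ has restriction to $\mathcal R$ equal to $\mathbf s_X$. In particular, if $X=\mathcal R$, then $s_{X_i}H^n$ converges weakly to $\mathbf s_X$.
\item Isometries between open subsets of noncollapsed limits preserve these measures. If an open set $V\subset X$ is a smooth Riemannian manifold, then $s_{X_i}H^n$ converges weakly on $V$ to $s_VH^n$.
\end{enumerate}
\end{theorem}

The difficulty is already visible when smoothed convex polytopes converge to a round sphere. All the curvature sits near thin sets of codimension two, on which harmonic coordinates degenerate. The Hessians of these coordinates do not converge strongly in $L^2$, and Bochner's formula loses the curvature.

\subsection{Smooth limits}
Taking a smooth limit in Theorem \ref{main} gives the following.

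\begin{corollary}\label{eh}
Let $X_i\in M(n,K,d)$ converge to a smooth closed Riemannian $n$-manifold $X$. Then
\[\lim_{i\to\infty}\int_{X_i}s_{X_i}\,dH^n=\int_Xs_X\,dH^n.\]
Both upper and lower bounds on the scalar curvature pass to $X$. The Yamabe constant and each eigenvalue of the conformal Laplacian are upper semicontinuous along the sequence.
\end{corollary}

Thus a lower Ricci bound which is optimal for an Einstein limit forces the approximating manifolds to be almost Einstein.

\begin{corollary}\label{ein}
If moreover $\Ric_X=K(n-1)g_X$, then $\Ric_{X_i}-K(n-1)g_{X_i}$ tends to zero in $L^1$. In particular, for every $\eta>0$ there is $\delta>0$ such that every closed $n$-manifold $M$ with $\Ric\ge n-1$ and $H^n(M)\ge(1-\delta)H^n(\mathbf S^n)$ satisfies $\int_M|\Ric-(n-1)g|\,dH^n\le\eta$.
\end{corollary}

\subsection{Cone points}
In the theorem of Lebedeva-Petrunin, a singular stratum of codimension two with cone angle $2\pi\beta$ carries the Gauss-Bonnet density $4\pi(1-\beta)$.

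\medskip\noindent
\textbf{Question 2.} Does this remain true under a lower Ricci bound?
\medskip

It does not, and no other formula in terms of $X$ can replace it.

\begin{theorem}\label{cone}
For every $\beta\in(0,1)$ there is a compact space $X$, smooth except along a torus $S$ of codimension two with cone angle $2\pi\beta$, with the following property. For every
\[\theta\in[4\pi(1-\beta),\,2\pi(\beta^{-1}-\beta)]\]
there are closed $n$-manifolds $X_i\to X$ with $\Ric_{X_i}\ge-\ep_i$, $\ep_i\to0$, such that $s_{X_i}H^n$ converges weakly to $s_{X\setminus S}H^n+\theta H^{n-2}|_S$.
\end{theorem}

So the restriction to $\mathcal R$ in Theorem \ref{main} is necessary. We do not determine whether this interval contains every possible density, and we prove no estimate near points which are far from Euclidean at all scales.

\subsection{Organization of the paper}
Section 2 collects facts on harmonic charts and the heat kernel. In a harmonic chart, the scalar curvature is the Laplacian of a function which converges, plus a term $Q$ which is quadratic in the Hessians. The task is to show that concentration of the Hessians contributes nothing to the integral of $Q$.

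Section 3 treats the balls on which the Bochner energy is concentrated. There the energy satisfies a linear Bianchi identity, so it behaves like the generalized varifolds of Ambrosio-Soner \cite{as}.

Section 4 proves the main estimate by induction on the radius. Its central step is Proposition \ref{tilt}: a harmonic function with small Bochner energy has almost unit gradient on most of the \textit{curvature} measure. The cancellation in $Q$ then comes from a Gauss-Bonnet formula on two-dimensional level sets. Slicing by functions in this way goes back to \cite{pe,lp}; see also \cite{st}. Producing almost parallel fields from the entropy at several points is the sharp cone splitting idea of Cheeger-Jiang-Naber \cite{cjn}.

Theorem \ref{main} and its corollaries are proved in Section 5. Section 6 proves Theorem \ref{cone} by warped products with a slowly varying cone angle, a familiar device (compare \cite{cn}).

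\section{Preliminaries}
\subsection{Notation}
In Sections 2--4, $M$ is a closed $n$-manifold with $\Ric\ge-\kappa g$, where $\kappa>0$. We put
\[\Delta=\dv\nabla,\qquad \Ric^+=\Ric+\kappa g,\qquad \mu=(s_M+n\kappa)H^n\ge0.\]
Integrals are taken with respect to $H^n$ unless a measure is indicated, and $|B|=H^n(B)$. Constants $C,c>0$ depend only on $n$. The symbol $\Psi(\ep_1,\dots,\ep_k;L)$ denotes a quantity which tends to zero with the $\ep_j$ when $n$ and $L$ are fixed.

For $B=B_r(x)$ we write $r_B=r$ and $tB=B_{tr}(x)$. The inclusion $B_{r'}(x')\subset B_r(x)$ will always mean $d(x,x')+r'\le r$. For a smooth function $\zeta$ let
\[\|\zeta\|_B=\sup\left(|\zeta|+r|\nabla\zeta|+r^2|\Delta\zeta|\right).\]
Set $q=2n/(n+1)$ and $q'=2n/(n-1)$. These exponents are conjugate, and $q'$ is the Sobolev exponent of $q$. We use freely the Sobolev-Poincar\'e inequalities on balls \cite{ms}, the Cheng-Yau gradient estimate, and the Li-Yau bounds for the heat kernel and the Green function.

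\subsection{Charts}
Let $u:\overline B_R(o)\to\R^n$ be harmonic, and suppose that the matrix $G=(\langle\nabla u_a,\nabla u_b\rangle)$ is positive definite. For a ball $B$ in the domain put $G_B=\fint_BG$. Let $T_B$ be the lower triangular matrix with positive diagonal and $T_BG_BT_B^t=I$, and put $u^B=T_Bu$. A superscript $B$ marks objects formed from $u^B$. We write $u_\xi=\xi\cdot u$ for $\xi\in\R^n$.

\begin{definition}
The map $u$ is an \textit{$\ep$-chart} if $\kappa R^2\le\ep$ and every ball $B=B_r(x)$ in its domain satisfies
\[d_{GH}(B_{r/\ep}(x),B_{r/\ep}(0_n))\le\ep r,\qquad \fint_B|G^B-I|\le\ep,\qquad G^B\le(1+\ep)I\ \text{on }B.\]
To \textit{normalize} $B$ is to rescale the metric so that $r=1$ and to replace $u$ by $u^B-u^B(x)$.
\end{definition}

The following is the transformation theorem of \cite[Section 7]{cjn} for $n$ functions; see also \cite[Section 3]{hp}. The pointwise bound on $G^B$ follows from the mean value inequality on $2B$.

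\begin{theorem}[\cite{cjn}]\label{trans}
For every $\ep>0$ there is $\delta>0$ as follows. If $\kappa\le\delta$, $d_{GH}(B_{1/\delta}(o),B_{1/\delta}(0_n))\le\delta$, and $u:B_4(o)\to\R^n$ is harmonic with $\fint_{B_4(o)}|G-I|\le\delta$, then $u$ is an $\ep$-chart on $\overline B_1(o)$.
\end{theorem}

From now on $u$ is an $\ep$-chart with $\ep\le\ep(n)$. If $2LB$ lies in the domain, a compactness argument shows that $u^B-u^B(x)$ is a $\Psi(\ep;L)r$-Gromov-Hausdorff approximation on $LB$. Fix $\Phi\in C_c^\infty(B_{3/2}(0_n))$ with $0\le\Phi\le1$ and $\Phi=1$ on $B_{5/4}(0_n)$. When $4B$ lies in the domain, define $\zeta_B=\Phi((u^B-u^B(x))/r)$ on $2B$, and $\zeta_B=0$ elsewhere. Then $\zeta_B=1$ on $B$ and $\|\zeta_B\|_B\le C$.

\begin{lemma}\label{deg}
\begin{enumerate}
\item If $B'\subset B$ and $r_{B'}=tr_B$, then
\[\tfrac12t^{1/10}G_B\le G_{B'}\le(1+\ep)G_B.\]
\item If $2B$ lies in the domain and $\ep\le\ep(n,p)$, then $\fint_B|(G^B)^{-1}|^p\le C(n,p)$.
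\end{enumerate}
\end{lemma}
\begin{proof}
The upper bound in (1) is immediate. For the lower bound, join $B'$ to $B$ by nested balls whose radii at most double. Each step loses a factor $1-C\ep$.

For (2), let $a_k$ be the supremum, over all such $B$, of the proportion of $B$ on which the least eigenvalue of $G^B$ is at most $4^{-k}$. At a point $y$ where this eigenvalue is at most $1/4$, take the largest dyadic $t\le r_B/100$ with $\fint_{B_t(y)}|G^B-I|\ge1/2$. Then $t\le\Psi(\ep)r_B$ and $G_{B_{8t}(y)}\ge G_B/2$. By Vitali's lemma, some of the balls $B_{8t}(y)$ cover all such points and have total volume at most $C\ep|B|$. Hence $a_{k+1}\le C\ep a_k$.
\end{proof}

\subsection{Bochner energy}
Define a nonnegative matrix by
\[\nu_{ab}=\langle\Hess\,u_a,\Hess\,u_b\rangle+\Ric^+(\nabla u_a,\nabla u_b),\]
and put $\nu_\xi=\nu(\xi,\xi)$. Bochner's formula reads
\begin{equation}\label{boch}
\tfrac12\Delta G=\nu-\kappa G.
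\end{equation}
The \textit{energy} of $B=B_r(x)$ is the scale invariant number
\[D(B)=D(x,r)=r^{2-n}\int_B\tr\nu^B+\kappa r^2.\]
Testing \eqref{boch} with $\zeta_B$ gives $D(B)\le C\ep$ when $4B$ lies in the domain. The Poincar\'e inequality gives
\begin{equation}\label{poin}
\fint_B|G^B-I|\le C\sqrt{D(B)}.
\end{equation}
By Lemma \ref{deg}, balls $B_k\subset B$ of radius $tr$ with bounded overlap satisfy
\begin{equation}\label{sub}
\sum_kD(B_k)(tr)^{n-2}\le Ct^{-1/10}D(B)r^{n-2}.
\end{equation}

Let $\partial_a=\langle\nabla u_a,\nabla\cdot\rangle$. For a symmetric matrix valued function $P$ put
\[h_{abc}(P)=\tfrac12(\partial_bP_{ac}+\partial_cP_{ab}-\partial_aP_{bc}),\qquad \mathcal Q(P)=\sum_{a,b,c}h_{abc}(P)h_{bac}(P).\]
Then $h_{abc}(G)=\Hess\,u_a(\nabla u_b,\nabla u_c)$. Let $\phi=\frac12\log\det G$ and define $Q$ by
\begin{equation}\label{scal}
s_M=\Delta\phi+Q.
\end{equation}
The function $Q$ is unchanged by linear changes of $u$. At a point where $G=I$, \eqref{boch} gives
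\[\Delta\phi=s_M+\sum h_{abc}^2-\tfrac12\sum(h_{abc}+h_{bac})^2,\]
so $Q=\mathcal Q(G)$ there. Consequently
\begin{equation}\label{QQ}
|Q-\mathcal Q(G)|\le C|G-I||\nabla G|^2\quad\text{wherever }|G-I|\le1/2.
\end{equation}

\begin{lemma}\label{repl}
Let $B$ be normalized, with $20B$ in the domain, and let $D_0=D(10B)$. For $\rho\in[3,4]$ let $P$ be harmonic on $\rho B$ with $F:=G-P\in H^{1,2}_0(\rho B)$.
\begin{enumerate}
\item $\|\nabla F\|_{L^1}+\|\nabla F\|_{L^2}^2\le CD_0$, and $\int_{\{|F|\le t\}}|\nabla F|^2\le CtD_0$ for $t>0$.
\item On $2B$, $|P-I|+|\nabla P|\le C(\|G-I\|_{L^1(4B)}+D_0)\le C\sqrt{D_0}$.
\item For $x\in4B$ and $|\xi|=1$,
\[1-|\nabla u_\xi|^2(x)\le C\sqrt\ep+C\int_{B_{1/64}(x)}d(x,\cdot)^{2-n}\nu_\xi.\]
\item If $\zeta$ is supported in $8B$ and $\|\zeta\|_B\le1$, then
\[\left|\int\phi\Delta\zeta-\int\zeta\tr\nu\right|\le C(\kappa+\|G-I\|^2_{L^{q'}(8B)})\le CD_0.\]
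\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|\Delta F\|_{L^1}\le CD_0$ and $\|\nabla F\|_{L^2}^2\le\|\nabla G\|_{L^2(4B)}^2\le CD_0$. Testing with truncations of the entries of $F$ gives the last bound in (1). Together with the Sobolev inequality it yields
\[H^n(\{|\nabla F|>\lambda\})\le CtD_0\lambda^{-2}+C(D_0/t)^{n/(n-2)}\qquad(t,\lambda>0).\]
Optimizing in $t$ bounds $\nabla F$ in weak $L^{n/(n-1)}$ by $CD_0$. This proves (1), and (2) follows from the gradient estimate.

For (3), take the harmonic replacement on $B_{1/64}(x)$ instead, and represent $F(x)$ by the Green function. For (4), use \eqref{boch}, the inequality $|\phi-\frac12\tr(G-I)|\le C|G^{-1}||G-I|^2$, and Lemma \ref{deg} with $p=n$.
\end{proof}

\subsection{Entropy}
Let $H_t$ be the heat kernel based at $y$, and let $f_t=-\log H_t$. Define
\begin{align*}
E(y,r)&=\int_{r^2}^{2r^2}t\int_M\left(\left|\Hess f_t-\frac g{2t}\right|^2+\Ric^+(\nabla f_t,\nabla f_t)\right)H_t\,dt,\\
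Y_{y,r}&=r^{-2}\int_{r^2}^{2r^2}2t\nabla f_t\,dt.
\end{align*}
For a normalized ball $B$ and a vector field $W$, put $\overline W=\fint_Bdu(W)\in\R^n$.

\begin{lemma}\label{ent}
\begin{enumerate}
\item If $B_r(y)$ lies in the domain, then $\sum_{j\ge0}E(y,2^{-j}r)\le\Psi(\ep)$.
\item If $B$ is normalized, $2LB$ lies in the domain, $L\ge2$ and $y\in2B$, then $Y_y:=Y_{y,1}$ satisfies
\[\int_{LB}\left(|\nabla Y_y-I|^2+\Ric^+(Y_y,Y_y)\right)\le C(n,L)E(y,1),\]
and $|\overline{Y_y}+u(y)-\fint_Bu|\le\Psi(\ep)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=1$, $\mathcal N(t)=\int f_tH_t-\frac n2\log(4\pi et)$ and $\mathcal W=(t\mathcal N)'$. Ni's formula \cite{ni} states that $\mathcal W(0+)=0$ and
\[\mathcal W'=-2t\int\left(\left|\Hess f_t-\frac g{2t}\right|^2+\Ric(\nabla f_t,\nabla f_t)\right)H_t.\]
The Li-Yau inequality gives $t\int|\nabla f_t|^2H_t\le C$ for $t\le3$. Hence $\mathcal W-C\kappa t$ is nonincreasing there, and the sum in (1) is at most $|3\mathcal N(3)-2\mathcal N(2)|+C\kappa$. As $\ep\to0$, the heat kernels converge locally uniformly to the Euclidean one \cite{di}, with Gaussian bounds. So this quantity tends to zero.

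The same convergence proves the last assertion, since $Y_y(z)=z-y$ on $\R^n$. The integral estimate follows from Jensen's inequality and the lower bound for $H_t$.
\end{proof}

\section{Dominant balls}
\begin{definition}
A ball $B$ is \textit{$N$-dominant} if $2^NB$ lies in the domain and $D(2^jB)\le2^{1+j/2}D(B)$ for $0\le j\le N$.
\end{definition}

In this section $B$ is $N$-dominant and normalized, $N$ is large, $D=D(B)$ and $k=G-I$. Here and below, $\omega$ denotes a quantity of the form $\Psi(\ep,1/N)$.

\subsection{Linearization}
On a dominant ball the Hessian is much smaller in $L^q$ than its energy suggests.

\begin{lemma}\label{small}
For every $L\ge1$,
\[\kappa+\|\Hess\,u\|^2_{L^q(LB)}+\|k\|^2_{L^{q'}(LB)}\le\Psi(\ep,1/N;L)D.\]
\end{lemma}
\begin{proof}
We may decrease $N$, so it suffices to let $\ep\to0$ first and $N\to\infty$ afterwards. Dominance gives $\kappa\le2^{1-3N/2}D$.

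Apply Lemma \ref{repl} to $2^{N-5}B$, whose normalization differs from that of $B$ by $\Psi(\ep;N)$. On $LB$ we get $G=P+F$ with
\[|\nabla P|^2\le C2^{-3N/2}D,\qquad\|\nabla F\|_{L^1}+\|\nabla F\|_{L^2}^2\le C(n,N)D.\]
Fix $q_1\in(q,2)$. Interpolation gives $\|\nabla F\|_{L^{q_1}}^2\le C(n,N)D^{1+c}$, and $D\le C\ep$. Thus $\|\nabla G\|^2_{L^{q_1}(LB)}\le\Psi D$. To finish, use $|\Hess\,u|\le C|G^{-1}||\nabla G|$ with Lemma \ref{deg}, and the Sobolev-Poincar\'e inequality.
\end{proof}

Let $e_1,\dots,e_n$ be the Gram-Schmidt frame of $\nabla u_1,\dots,\nabla u_n$, and put
\[Z=\sum_a(\dv e_a)e_a,\qquad J=|du_1\wedge\dots\wedge du_{n-2}|.\]
Passing from $u$ to $u^{B'}$, for any ball $B'$, leaves $Z$ unchanged and multiplies $J$ by a constant.

\begin{lemma}\label{flux}
If $\zeta$ is supported in $8B$ and $\|\zeta\|_B\le1$, then
\[\left|2\int J\langle\nabla\zeta,Z\rangle-\int\phi\Delta\zeta\right|\le\omega D.\]
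\end{lemma}
\begin{proof}
Write $\equiv$ for equality up to terms bounded by $C|G^{-1}|^C|k||\Hess\,u|$. By H\"older's inequality and Lemmas \ref{deg} and \ref{small}, such terms have integral at most $C\|k\|_{L^{q'}}\|\Hess\,u\|_{L^2}\le\omega D$ over $8B$.

We have $e_a=\sum_bS_{ab}\nabla u_b$, where $S$ is a smooth function of $G$ with $SGS^t=I$. Its linearization at $I$ is $-k/2+\Omega$, with $\Omega$ antisymmetric and linear in $k$. Since $u$ is harmonic, $\dv e_a=\sum_b\partial_bS_{ab}$ and
\[\sum_b\partial_bk_{ab}=\sum_b\left(h_{abb}(G)+h_{bab}(G)\right)\equiv\tfrac12\partial_a\tr k\equiv\partial_a\phi.\]
Therefore $2JZ\equiv-\nabla\phi+2\sum_{a,b}(\partial_b\Omega_{ab})\nabla u_a$. Finally,
\[\sum_{a,b}\int\partial_b\Omega_{ab}\,\partial_a\zeta=-\sum_{a,b}\int\Omega_{ab}\left(\Hess\,\zeta(\nabla u_a,\nabla u_b)+\Hess\,u_a(\nabla u_b,\nabla\zeta)\right).\]
The first term on the right vanishes by antisymmetry, and the second is of the negligible type.
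\end{proof}

\subsection{The Bianchi identity}
\begin{proposition}\label{struct}
There are $A\ge40$ and $\delta_0>0$, depending only on $n$, such that the following hold when $N\ge N(n)$ and $\ep\le\ep(n)$.
\begin{enumerate}
\item The covariance matrix of $u$, with respect to the probability measure proportional to $\zeta_B\tr\nu\,H^n$, has at least $n-2$ eigenvalues greater than $\delta_0$.
\item Let $\Pi\subset\R^n$ be an $(n-2)$-dimensional subspace with $\int_{AB}\nu_\xi\le\delta_0D|\xi|^2$ for $\xi\in\Pi$. Then $\int_{2B}\nu_b\ge D|b|^2/4$ for all $b\perp\Pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a sequence of counterexamples with $A,N\to\infty$ and $\delta_0,\ep\to0$. Push $D^{-1}\nu H^n$ forward by $u$, on balls whose radii tend slowly to infinity. A subsequence converges to a nonnegative matrix valued measure $\Lambda$ on $\R^n$. Its trace $\lambda$ satisfies
\begin{equation}\label{growth}
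\lambda(\overline B_1)\ge1,\qquad\lambda(B_t)\le Ct^{n-3/2}\quad(t\ge1).
\end{equation}

We claim that
\begin{equation}\label{bianchi}
\dv\left(\tfrac12\lambda I-\Lambda\right)=0.
\end{equation}
Let $\psi\in C_c^\infty(\R^n)$, and let $\chi$ be its Euclidean Laplacian. In the next formulas subscripts on functions denote Euclidean derivatives evaluated at $u$, and repeated indices are summed. For any $f\in C^\infty_c(\R^n)$ we have
\[\int G_{bc}f_b=0,\qquad\int f_c\sqrt{\det G}=0.\]
The first identity holds because $u_c$ is harmonic, and the second because $f_c\,du_1\wedge\dots\wedge du_n$ is exact. Up to errors $O(\kappa+\int|k|^2)=o(D)$, \eqref{boch} now gives
\begin{align*}
2\int\nu_{bc}\psi_b&=\int G_{bc}G_{de}\psi_{bde}=\int\left(G_{bc}\chi_b+G_{de}\psi_{cde}-\chi_c\right)=-\int\chi_c,\\
\int\tr\nu\,\psi_c&=\frac12\int\tr k\,\chi_c=\int(\sqrt{\det G}-1)\chi_c=-\int\chi_c.
\end{align*}
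This proves \eqref{bianchi}.

The tensor in \eqref{bianchi} has trace $\frac{n-2}2\lambda$ and is at most $\frac12\lambda I$. Testing it with $f(|z-z_0|)(z-z_0)$, for nonincreasing $f$, shows that $t^{2-n}\lambda(B_t(z_0))$ is nondecreasing. Hence $\lambda$ vanishes on affine subspaces of dimension $n-3$. So (1) cannot fail along the sequence.

If (2) fails, then $\Lambda$ annihilates a limit subspace $\Pi$. By \eqref{bianchi}, $\lambda$ is invariant under translations along $\Pi$. Moreover the trace free part of $\Lambda|_{\Pi^\perp}$ satisfies the Cauchy-Riemann equations in the variable of $\Pi^\perp$. Integrate it against a test function on $\Pi$. We obtain an entire function whose $L^1$-norm on the disc of radius $t$ is $O(t^{1/2})$, by \eqref{growth} and the invariance of $\lambda$. Such a function is zero. Thus $\Lambda(b,b)=\frac12\lambda|b|^2$ for $b\perp\Pi$, and \eqref{growth} gives a contradiction.
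\end{proof}

\section{The main estimate}
\begin{theorem}\label{key}
For every $\eta>0$ there is $\ep>0$ such that the following holds for every $\ep$-chart. Let $B$ be a normalized ball with $20B$ in the domain, and let $P$ be as in Lemma \ref{repl}. Then, for all smooth $\zeta$ supported in $2B$,
\begin{equation}\label{keyeq}
\left|\int\zeta\left(Q-\mathcal Q(P)\right)\right|\le\eta\|\zeta\|_BD(10B).
\end{equation}
\end{theorem}

\subsection{Controlled balls}
We call a ball \textit{controlled} if, after normalization, it satisfies \eqref{keyeq} with $\eta=\eta_0$ for all $\zeta$ and $\rho$. The small constant $\eta_0=\eta_0(n)$ is fixed in the next lemma. We also fix a large $N_0=N_0(n)$, which may be increased in Proposition \ref{star}.

\begin{lemma}\label{ctrl}
Let $B$ be controlled and normalized.
\begin{enumerate}
\item $\mu(B)\le CD(10B)$, and $|\int\zeta Q|\le C\|\zeta\|_BD(10B)$ for $\zeta$ supported in $2B$.
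\item If $B$ is also $N_0$-dominant, then $\int\zeta_B\,d\mu\ge D(B)/2$. The covariance matrix of $u$ for the probability measure $m$ proportional to $\zeta_B\mu$ has at least $n-2$ eigenvalues greater than $\delta_0/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{scal} and Lemma \ref{repl}. If $B$ is $N$-dominant, Lemma \ref{small} improves the same computation to
\[\left|\int\zeta\,d\mu-\int\zeta\tr\nu\right|\le(C\eta_0+\omega)\|\zeta\|_BD(B).\]
Apply this to $\zeta_B$, $\zeta_Bu_a$ and $\zeta_Bu_au_b$, and use Proposition \ref{struct}(1).
\end{proof}

The next estimate is linear in the entropy term. This is what allows it to be summed over arbitrarily many scales.

\begin{proposition}\label{star}
Let $B$ be controlled, $N_0$-dominant and normalized. Put
\[D=D(B),\qquad\mathcal E=D^{-1}\int_{2B}E(\cdot,1)\,d\mu,\qquad\alpha(\xi)=\|\Hess\,u_\xi\|_{L^q(2AB)}.\]
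\begin{enumerate}
\item There is an $(n-2)$-dimensional subspace $\Pi\subset\R^n$ such that
\[\int_{AB}\nu_\xi\le C\alpha(\xi)^2+C(\mathcal E+\kappa)|\xi|^2\qquad(\xi\in\Pi).\]
\item For every $\xi\in\R^n$,
\[\int_{AB}\nu_\xi\le CD^{-1}\alpha(\xi)^2+C(\mathcal E+\kappa)|\xi|^2.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Norms are taken on $2AB$ unless indicated. Consider the nonnegative form
\[\mathcal B(V,W)=\int\zeta_{AB}\left(\langle\nabla V,\nabla W\rangle+\Ric^+(V,W)\right)\]
on vector fields, and abbreviate $\nabla u_\xi$ by $\xi$ in its arguments. We prove both bounds for $\mathcal B(\xi,\xi)$. Since $\dv\Hess\,u_\xi=\Ric(\nabla u_\xi)$, integration by parts gives
\begin{equation}\label{jacobi}
|\mathcal B(\xi,W)|\le C(\alpha(\xi)+\kappa|\xi|)\|W\|_{L^{q'}}.
\end{equation}

We also need the inequality
\begin{equation}\label{vpoin}
\|W\|_{L^{q'}}\le C\left(\|\nabla W\|_{L^q}+|\overline W|\right).
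\end{equation}
The Sobolev inequality for $|W|$ bounds the left side by $C(\|\nabla W\|_{L^q}+\|W\|_{L^1(B)})$. Next, $|W|\le|du(W)|+|G-I||W|$. So the Poincar\'e inequality for $du(W)$ gives
\[\|W\|_{L^1(B)}\le C(|\overline W|+\|\nabla W\|_{L^1(B)})+C\sqrt\ep\,\|W\|_{L^2(B)}.\]
Absorbing the last term proves \eqref{vpoin}.

(1) By Lemmas \ref{ent} and \ref{ctrl}, the covariance matrix $\Sigma$ of $y\mapsto\overline{Y_y}$ under $m$ has $n-2$ eigenvalues greater than $\delta_0/4$. Let $\Pi$ be spanned by corresponding eigenvectors. For a unit vector $\xi\in\Pi$ put
\[\gamma(y)=\Big\langle(\Sigma|_\Pi)^{-1}\xi,\ \overline{Y_y}-\int\overline{Y_z}\,dm(z)\Big\rangle,\qquad W=\int\gamma(y)Y_y\,dm(y).\]
Then $\int\gamma\,dm=0$, $\int\gamma^2dm\le C$ and $\overline W=\xi$. Hence $\nabla W=\int\gamma(y)(\nabla Y_y-I)\,dm(y)$. By Lemma \ref{ent}, $\|\nabla W\|_{L^2}^2+\mathcal B(W,W)\le C\mathcal E$. Since $\overline{\nabla u_\xi}=\xi$, \eqref{jacobi} and \eqref{vpoin} yield
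\begin{align*}
\mathcal B(\xi,\xi)&=\mathcal B(\xi,\nabla u_\xi-W)+\mathcal B(\xi,W)\\
&\le C(\alpha(\xi)+\kappa)(\alpha(\xi)+\sqrt{\mathcal E})+C\sqrt{\mathcal B(\xi,\xi)\,\mathcal E}.
\end{align*}
This proves (1).

(2) We always have $\mathcal B(\xi,\xi)\le CD|\xi|^2$, so we may assume $\mathcal E\le cD$ for a small $c$. By Lemma \ref{small}, $\kappa\le\omega D$ and $\alpha(\xi)^2\le\omega D|\xi|^2$. Hence (1) and Proposition \ref{struct}(2) give $\mathcal B(b,b)\ge D|b|^2/4$ for $b\perp\Pi$.

Write $\xi=\xi'+b$ with $\xi'\in\Pi$ and $b\perp\Pi$. By \eqref{jacobi},
\[\mathcal B(b,b)=\mathcal B(\xi,b)-\mathcal B(\xi',b)\le\left(\frac{C(\alpha(\xi)+\kappa|\xi|)}{\sqrt D}+\sqrt{\mathcal B(\xi',\xi')}\right)\sqrt{\mathcal B(b,b)}.\]
By (1) and the bound $\alpha(b)^2\le4\omega\mathcal B(b,b)$,
\[\mathcal B(\xi',\xi')\le C\alpha(\xi)^2+C(\mathcal E+\kappa)|\xi|^2+C\omega\mathcal B(b,b).\]
If $N_0$ is large and $\ep$ is small, the last term can be absorbed. Since $\kappa\le D\le1$, both $\mathcal B(b,b)$ and $\mathcal B(\xi',\xi')$ then satisfy the bound in (2).
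\end{proof}

\subsection{Record radii}\label{records}
Let $B_0$ be a normalized ball with $20B_0$ in the domain, and put $D_0=D(10B_0)$. We make the inductive assumption
\begin{equation}\label{ind}
\text{every ball $B$ with $20B\subset20B_0$ and $r_B\le r_{B_0}/2$ is controlled.}
\end{equation}
Covering by balls of radius $1/4$ and using Lemma \ref{ctrl}, we get $\mu(6B_0)\le CD_0$.

In what follows $r$ and $t$ run over $1,1/2,1/4,\dots$. For $x\in4B_0$ put
\[D^*(x,r)=\max_{t\ge r}\,(r/t)^{1/2}D(x,t),\]
and call $r$ a \textit{record} at $x$ if $D(x,r)=D^*(x,r)$. For $N\ge N_0$ let $\mathcal D_N$ be the family of balls $B_r(x)$ such that $x\in4B_0$ and $r\le2^{-N}$ is a record at $x$. These balls are $N$-dominant. Their radii are bounded below by a positive number depending on $M$ and $u$, because $D(x,r)=O(r^2)$ while $D^*(x,r)\ge\kappa r^{1/2}$.

Summing geometric series between consecutive records gives
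\begin{equation}\label{sumrec}
\sum_rD^*(x,r)\le CN\ep+C\sum_{r:\,B_r(x)\in\mathcal D_N}D(x,r).
\end{equation}
By Lemma \ref{ctrl}, $\mu(B_r(x))\le CD^*(x,r)r^{n-2}$ for $r\le1/16$. For $B\in\mathcal D_N$ and $\zeta$ supported in $8B$, the same lemma applied to $B$, $4B$ and $8B$ gives
\begin{equation}\label{two}
\begin{gathered}
cD(B)r_B^{n-2}\le\mu(2B)\le\mu(8B)\le CD(B)r_B^{n-2},\\
\left|\int\zeta Q\right|\le C\|\zeta\|_B\,\mu(2B).
\end{gathered}
\end{equation}

A family $\mathcal F\subset\mathcal D_N$ is \textit{separated} if its balls of each radius $r$ have $r$-separated centers. A \textit{net} of $\mathcal G\subset\mathcal D_N$ is a maximal separated subfamily. If $B_r(x)\in\mathcal G$, then $x$ lies in a ball $B$ of the net with radius $r$, and $D(x,r)\le CD(2B)\le CD(B)$.

\begin{lemma}\label{carl}
Let $\mathcal F\subset\mathcal D_N$ be separated. Then $\sum_{B\in\mathcal F}|B|\le C2^{-N}$, and for $f\ge0$,
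\[\sum_{B\in\mathcal F}|B|\left(\fint_{2AB}f^q\right)^{2/q}\le C\int_{5B_0}f^2,\qquad\sum_{B\in\mathcal F}\int_{2B}E(\cdot,r_B)\,d\mu\le\Psi(\ep)D_0.\]
\end{lemma}
\begin{proof}
Let $B'$ be a ball of radius $\varrho\le1/4$. If $B\in\mathcal F$ has radius $r$ and $B\subset B'$, the record property gives $D(B)\ge c(r/\varrho)^{1/2}D(B')$. By \eqref{sub}, the total volume of all such balls of radius $r$ is at most $C(r/\varrho)^{7/5}|B'|$. This proves the first bound. It also shows that $\sum_{B\subset B'}|B|\le C|B'|$ for every ball $B'$.

Let $\mathcal M$ be the maximal function of $f^q1_{5B_0}$. The balls of $\mathcal F$ with $\fint_{2AB}f^q>\lambda$ lie in $\{\mathcal M>c\lambda\}$. By Vitali's lemma and the packing bound, their total volume is at most $CH^n(\{\mathcal M>c\lambda\})$. Integrating in $\lambda$ and using the maximal theorem in $L^{2/q}$ proves the second bound. The third follows from bounded overlap at each radius, Lemma \ref{ent}(1), and $\mu(6B_0)\le CD_0$.
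\end{proof}

\begin{lemma}\label{cover}
\begin{enumerate}
\item Suppose that $x\in4B_0$, $|G(x)-I|\ge\theta$ and $\ep\le\ep(n,\theta,N)$. If $r$ is the smallest record at $x$, then $B_r(x)\in\mathcal D_N$, and $G\le(1+C\sqrt\ep)G(x)$ on $B_{2r}(x)$.
\item Assign to each point of a set $\mathcal Z$ a ball of $\mathcal D_N$ centered there. Then there are finitely many assigned balls $B_j$ $(j\ge1)$ with disjoint doubles, and smooth $\psi_j\ge0$ supported in $8B_j$ with $\|\psi_j\|_{B_j}\le C$, such that $\psi_0:=1-\sum_j\psi_j$ is nonnegative and vanishes on $\mathcal Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $t\le r$ we have $D(x,t)\le C\ep(t/r)^{1/2}$. By \eqref{poin}, the matrices $G(x)$ and $G_{B_r(x)}$ therefore agree up to a factor $1+C\sqrt\ep$. If $r>2^{-N}$, this gives $|G(x)-I|\le\Psi(\ep;N)$, which is excluded. The bound on $B_{2r}(x)$ follows from the definition of a chart.

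(2) Choose balls greedily, largest first, keeping their doubles disjoint. Then the balls $4B_j$ cover $\mathcal Z$. Put $\psi_j=\zeta_{4B_j}\prod_{i<j}(1-\zeta_{4B_i})$. Each point lies in at most $C$ supports of each radius, so the derivative bounds follow by summing over the dyadic radii $r\ge r_{B_j}$.
\end{proof}

\subsection{Degeneration on the curvature measure}
\begin{proposition}\label{tilt}
Under \eqref{ind}, for every unit vector $\xi$,
\[\int_{3B_0}\left(1-|\nabla u_\xi|^2\right)_+d\mu\le C\int_{10B_0}\nu_\xi+\Psi(\ep)D_0.\]
\end{proposition}
\begin{proof}
Let $\mathcal F$ be a net of $\mathcal D_{N_0}$. By Lemma \ref{repl}(3), Fubini's theorem and \eqref{sumrec}, the left side is at most
\begin{align*}
&C\sqrt\ep D_0+C\int_{4B_0}\nu_\xi(y)\sum_{r\le1/64}r^{2-n}\mu(B_r(y))\,dH^n(y)\\
&\qquad\le C\sqrt\ep D_0+C\sum_{B\in\mathcal F}D(B)\int_B\nu_\xi.
\end{align*}
For $B\in\mathcal F$ of radius $r$ we have $G_B(\xi,\xi)\le2$. So Proposition \ref{star}(2), after scaling back, reads
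\[D(B)\int_B\nu_\xi\le C|B|\left(\fint_{2AB}|\Hess\,u_\xi|^q\right)^{2/q}+C\int_{2B}E(\cdot,r)\,d\mu+C\kappa D(B)r^n.\]
Sum the first two terms by Lemma \ref{carl}. By \eqref{sub}, the last terms sum to at most $C\kappa D_0$.
\end{proof}

\subsection{Slicing}
Let $G'$ be the Gram matrix of $\nabla u_1,\dots,\nabla u_{n-2}$, and let $h'$ be the norm of the Hessian of $(u_1,\dots,u_{n-2})$. The last two coordinates do not enter the error term of the next formula.

\begin{lemma}\label{gb}
Wherever $|G'-I|\le1/2$, we have $|Js_M+2\dv(JZ)|\le Ch'^2$.
\end{lemma}
\begin{proof}
For any vector field $V$,
\[\Ric(V,V)=\dv\left(\nabla_VV-(\dv V)V\right)+(\dv V)^2-\tr(\nabla V\circ\nabla V).\]
Since $\sum_a\nabla_{e_a}e_a=-Z$, summing over the frame gives
\[s_M=-2\dv Z+\sum_a\left((\dv e_a)^2-\tr(\nabla e_a\circ\nabla e_a)\right).\]
For $a\le n-2$ we have $|\nabla e_a|\le Ch'$. Put $e=e_{n-1}$, $f=e_n$ and $\vartheta=\langle\nabla e,f\rangle$, and let $\top$ denote the projection onto the span of $e_1,\dots,e_{n-2}$. Symmetry of the Hessians gives $\sum_{a\le n-2}\langle\nabla_{e_a}e_a,e\rangle=e(\log J)$, and likewise for $f$. Hence
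\[\dv e=\vartheta(f)-e(\log J),\qquad\dv f=-\vartheta(e)-f(\log J).\]
Moreover
\[\tr(\nabla e\circ\nabla e)+\tr(\nabla f\circ\nabla f)=\vartheta(f)^2+\vartheta(e)^2+2\vartheta([f,e]^\top)+O(h'^2).\]
Here $[f,e]^\top=0$, because $e$ and $f$ are tangent to the level sets of $(u_1,\dots,u_{n-2})$. Therefore
\begin{align*}
s_M&=-2\dv Z-2\vartheta(f)\,e(\log J)+2\vartheta(e)\,f(\log J)+O(h'^2)\\
&=-2\dv Z-2\langle\nabla\log J,Z\rangle+O(h'^2).
\end{align*}
Multiply by $J$.
\end{proof}

We call $B\in\mathcal D_N$ \textit{$\delta$-split} if $\int_{40B}\nu^B_\xi\le\delta D(B)r_B^{n-2}|\xi|^2$ for all $\xi$ in some $(n-2)$-dimensional subspace.

\begin{proposition}\label{split}
Assume \eqref{ind}. If $B\in\mathcal D_N$ is $\delta$-split and $\zeta$ is supported in $8B$, then
\[\left|\int\zeta Q\right|\le(C\delta+\omega)\|\zeta\|_B\,\mu(2B).\]
\end{proposition}
\begin{proof}
Normalize $B$, rotate $u$ so that the subspace is $\R^{n-2}\times\{0\}$, and assume $\|\zeta\|_B\le1$. Put $D=D(B)$ and $\tau=\sum_{a\le n-2}(1-|\nabla u_a|^2)_+$. The ball $4B$ satisfies \eqref{ind}, and its normalization differs from that of $B$ by $O(\ep)$. So Proposition \ref{tilt} gives
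\begin{equation}\label{tau}
\int_{12B}\tau\,d\mu\le(C\delta+\omega)D.
\end{equation}

Apply Lemma \ref{cover}, with $4B$ and $N_0$ in place of $B_0$ and $N$, to the set $\{x\in8B:|G'(x)-I|>1/2\}$ and the smallest records. This yields balls $B_j$ and functions $\psi_j$. By part (1) of that lemma and the bound $G\le(1+C\ep)I$, we have $\tau\ge1/4$ on each $2B_j$. Hence \eqref{two} and \eqref{tau} give
\begin{equation}\label{bad}
\sum_jD(B_j)r_{B_j}^{n-2}\le C\sum_j\mu(2B_j)\le(C\delta+\omega)D.
\end{equation}

Write $\equiv$ for equality up to $(C\delta+\omega)D$. We have $|1-J|\le C(\tau+\ep)$ and $\kappa\le\omega D$. Using \eqref{two}, \eqref{tau} and \eqref{bad}, and then Lemma \ref{gb}, we obtain
\[\int\zeta s_M\equiv\int\zeta\psi_0Js_M\equiv2\int J\langle\nabla(\zeta\psi_0),Z\rangle.\]
Apply Lemmas \ref{flux} and \ref{repl}(4) on $B_j$, noting that $J$ is a bounded multiple of $J^{B_j}$. They show that
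\[\left|\int J\langle\nabla(\zeta\psi_j),Z\rangle\right|\le CD(B_j)r_{B_j}^{n-2}.\]
By \eqref{bad} we may therefore replace $\zeta\psi_0$ by $\zeta$. Lemma \ref{flux} on $B$ now gives $\int\zeta s_M\equiv\int\phi\Delta\zeta$. By \eqref{scal} and \eqref{two} this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
We may assume $\eta\le\eta_0$. We will choose $\theta$ and $\delta$ small, then $N$ large, and finally $\ep$ small, all in terms of $n$ and $\eta$.

Let $B_0$ be a normalized ball satisfying \eqref{ind}, and let $\zeta$ be supported in $2B_0$ with $\|\zeta\|_{B_0}\le1$. Put
\[\mathcal Z=\{x\in2B_0:|G(x)-I|\ge\theta\}.\]
To $x\in\mathcal Z$ assign a $\delta$-split ball of $\mathcal D_N$ centered at $x$, if there is one. Otherwise assign the ball given by the smallest record. Let $B_j$ and $\psi_j$ be given by Lemma \ref{cover}.

\textit{Step 1: the split balls.} By Proposition \ref{split} and disjointness,
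\[\sum_{B_j\ \text{split}}\left|\int\zeta\psi_jQ\right|\le(C\delta+\omega)\mu(3B_0)\le(C\delta+\omega)D_0.\]

\textit{Step 2: the other balls.} Let $\mathcal F$ be a net of the balls in $\mathcal D_N$ which are not $\delta$-split. Once $\omega$ is small compared with $\delta$, Proposition \ref{star}(1) and Lemma \ref{small} show that every $B\in\mathcal F$ satisfies
\[\delta D(B)^2r_B^{n-2}\le C\int_{2B}E(\cdot,r_B)\,d\mu.\]
Put $\Theta=\sum_{B\in\mathcal F}D(B)1_{3B}$. By \eqref{two} and Lemma \ref{carl},
\[\int\Theta\,d\mu\le\delta^{-1}\Psi(\ep)D_0.\]

Suppose that $B_j$, with center $x_j$, is not split. No ball of $\mathcal D_N$ centered at $x_j$ is split, and each has radius at least $r_{B_j}$. By Lemma \ref{repl}(3), the bound $G\le(1+C\ep)I$, and \eqref{sumrec},
\[\theta\le C\sqrt\ep+CN\ep+C\sum_{r:\,B_r(x_j)\in\mathcal D_N}D(x_j,r).\]
Hence $\Theta\ge c\theta$ on $2B_j$. Using \eqref{two} again, we get
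\[\sum_{B_j\ \text{not split}}\left|\int\zeta\psi_jQ\right|\le C\sum_{B_j\ \text{not split}}\mu(2B_j)\le(\theta\delta)^{-1}\Psi(\ep)D_0.\]

\textit{Step 3: the remaining region.} Where $\zeta\psi_0\ne0$ we have $|G-I|<\theta$. By Lemma \ref{repl}(2), $F=G-P$ satisfies $|F|\le2\theta$ there. Lemma \ref{repl} then gives $\int|\zeta|\psi_0|\nabla F|^2\le C\theta D_0$, and $|\nabla P|^2\le CD_0$ on $2B_0$. With \eqref{QQ} we obtain
\[\left|\int\zeta\psi_0\left(Q-\mathcal Q(P)\right)\right|\le C\sqrt\theta D_0.\]
Finally, Lemma \ref{carl} gives
\[\int|\zeta|(1-\psi_0)|\mathcal Q(P)|\le CD_0\sum_j|B_j|\le C2^{-N}D_0.\]

The three steps prove \eqref{keyeq} for $B_0$ when the parameters are chosen in the stated order.

It remains to start the induction. For the given chart, $G$ is continuous and positive definite on a compact set. Hence $\mathcal Z$ is empty for all sufficiently small balls $B_0$. For those balls only the first estimate of Step 3 is needed, and it does not use \eqref{ind}. Since $\eta\le\eta_0$, the validity of \eqref{keyeq} for all radii at most $r$ implies \eqref{ind} for all radii at most $2r$. Finitely many doublings complete the proof. \qed

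\section{Convergence of scalar curvature}
We use the convergence theory of \cite{ho,ah}. Bounded sequences in $H^{1,2}$ subconverge strongly in $L^2$. Gradients of locally uniformly convergent harmonic functions converge strongly in $L^2_{\mathrm{loc}}$. A harmonic function on a ball of the limit is, on smaller balls and along a subsequence, a uniform limit of harmonic functions \cite[Corollary 1.3]{ho}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $X_i\to X$ and $X_i'\to X'$ be noncollapsed sequences with $\Ric\ge-\kappa g$. Suppose that a neighborhood of $o\in\mathcal R$ is identified isometrically with an open subset of $X'$. We show that the scalar curvature measures of both sequences are bounded near $o$, and that any two subsequential limits agree on the regular points near $o$. We pass to subsequences freely.

\textit{Step 1: common charts.} Let $\ep_0$ correspond to $\eta_0$ in Theorem \ref{key}. For small $R$ and large $i$, there are harmonic maps $u_i$ on $B_{8R}(o_i)\subset X_i$ with $\fint|G_i-I|$ as small as we wish \cite{cc0}. Their limit $u$ is also, on $B_{6R}(o)$, the limit of harmonic maps $u_i'$ on $X_i'$. By Theorem \ref{trans}, both $u_i$ and $u_i'$ are $\ep_0$-charts on balls of radius $R$.

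All balls are controlled by Theorem \ref{key}. So Lemma \ref{ctrl} bounds the measures $\mu_i$ and $\mu_i'$ on the balls of radius $R/20$. This proves (1), and $R$ can be chosen in terms of the limit space alone. Let $\mu$ and $\mu'$ be weak limits on $V=B_{R/20}(o)$.

For both sequences, $G_i$ converges strongly in $L^2$ to the Gram matrix $G$ of $u$. By Lemma \ref{deg}, $\phi_i$ converges strongly to $\phi=\frac12\log\det G$. By \eqref{boch}, $\nu_iH^n$ converges to the measure $\nu=\frac12\Delta G+\kappa GH^n$. Thus $G_B$, $\zeta_B$ and $D(B)$ are defined on $X$ in terms of $u$ alone. For each center we only use radii whose relevant multiples avoid the countably many spheres charged by $\tr\nu$, so that $D_i(B)\to D(B)$.

\textit{Step 2: comparison on small balls.} We claim that for $x\in\mathcal R\cap V$ and $B=B_r(x)$,
\begin{equation}\label{comp}
\left|\int\zeta_B\,d\mu-\int\zeta_B\,d\mu'\right|=o\left(D(10B)r^{n-2}\right)\qquad(r\to0).
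\end{equation}
Any blow-up at $x$ of the normalized maps $u^B$ is harmonic on $\R^n$. By Lemma \ref{deg}(1), its gradient grows at most like $|z|^{1/20}$, so it is an isometry. Fix $\ep>0$. By Theorem \ref{trans}, if $r$ is small and then $i$ is large, $u_i$ and $u_i'$ are $\ep$-charts on the balls approximating $20B$.

Choose $\rho\in[3,4]$ such that every Sobolev function vanishing outside the closure of $\rho B$ belongs to $H^{1,2}_0(\rho B)$. All but countably many $\rho$ have this property \cite{ah}. The functions $G_i^B-P_i$ are bounded in $H^{1,2}_0$. Hence, for both sequences, $P_i$ converges to the harmonic replacement $P$ of $G^B$ on $\rho B$, and the gradients converge strongly on $2B$.

Also $\Delta\zeta_B$ converges strongly, since it is an explicit function of $u^B$ and $G^B$. So $\int(\phi\Delta\zeta_B+\zeta_B\mathcal Q(P))$ has the same limit along both sequences. Now \eqref{scal} and Theorem \ref{key}, with $\eta$ arbitrarily small, give \eqref{comp}.

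\textit{Step 3: differentiation.} Put $\sigma=\mu+\mu'+\tr\nu+H^n$. We claim that each $x\in\mathcal R\cap V$ has arbitrarily small balls $B=B_r(x)$ with
\begin{equation}\label{doub}
D(10B)r^{n-2}+\sigma(10B)\le C_x\int\zeta_B\,d\sigma,
\end{equation}
where $C_x$ is independent of $r$. Define records at $x$ as in subsection \ref{records}, along a sequence of radii $2^{-j}r_0$.

Suppose first that there are infinitely many records. A small record ball is $N_0$-dominant in $X_i$ for large $i$, so Lemma \ref{ctrl} gives $\int\zeta_B\,d\mu\ge cD(B)r^{n-2}$. The same lemma and the record property bound the left side of \eqref{doub} by $C_xD(B)r^{n-2}$.

Suppose next that there are finitely many records. Then $D(x,r)=O(r^{1/2})$. By \eqref{poin}, the matrices $G_{B_r(x)}$ stay uniformly positive definite, and hence $D(10B)r^{n-2}\le C_x\sigma(10B)$. Since $\sigma(B)\ge cr^n$, there are arbitrarily small radii with $\sigma(16B)\le C\sigma(B)$. This proves \eqref{doub}.

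Write $\mu-\mu'=f\sigma$. For any finite measure, Vitali's lemma gives the weak type inequality for the maximal function $\sup_r\sigma(B_{5r}(x))^{-1}\int_{B_r(x)}|\cdot|\,d\sigma$. Therefore, for $\sigma$-almost every $x$,
\[\int_{2B}|f-f(x)|\,d\sigma=o(\sigma(10B)).\]
With \eqref{comp} and \eqref{doub} this gives $f(x)=0$ for $\sigma$-almost every regular point. Thus $\mu=\mu'$ on $\mathcal R\cap V$.

Define $\mathbf s_X$ locally as the restriction of $\mu-n\kappa H^n$ to $\mathcal R$. We have proved (2) and the first part of (3). If $X$ is smooth near $o$, a small ball around $o$ is isometric to a ball in a closed Riemannian manifold $X'$. Taking the constant sequence $X_i'=X'$ proves the rest of (3).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{eh} and \ref{ein}]
By Theorem \ref{main}, $s_{X_i}H^n$ converges weakly to $s_XH^n$. This gives the convergence of the integrals and the preservation of bounds.

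Every Lipschitz function on $X$ is, along a subsequence, a uniform limit of Lipschitz functions on $X_i$ whose gradients converge strongly in $L^2$ \cite[Theorem 4.2]{ho11}. The quadratic forms of the conformal Laplacians converge on such functions. The variational characterizations then give the semicontinuity statements.

In the Einstein case, $|\Ric_{X_i}-K(n-1)g_{X_i}|\le s_{X_i}-n(n-1)K$, and the integral of the right side tends to zero. The last assertion follows by contradiction, since almost maximal volume implies Gromov-Hausdorff closeness to $\mathbf S^n$ \cite{co}.
\end{proof}

\section{Examples along a cone singularity}
\begin{proof}[Proof of Theorem \ref{cone}]
Let $\Sigma$ be a nonnegatively curved sphere of revolution which is smooth except at one pole. Suppose that near this pole it contains the flat cone
\[\beta^{-2}da^2+a^2d\varphi^2,\qquad0\le a\le2,\quad\varphi\in\R/2\pi\mathbf Z.\]
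Let $X=\Sigma\times T^{n-2}$ with a flat product torus, and let $x$ be the coordinate on one circle factor.

Choose smooth functions $\chi_i:(0,1)\to[0,1]$ with compact support. We require $\chi_i$ to be nondecreasing on $(0,1/2]$, equal to $1$ on $[1/i,1/2]$, and independent of $i$ on $[1/2,1)$. Then $L_i=\int_0^1\chi_i(t)\,dt/t\to\infty$. For $\gamma\in[0,1]$ define functions $\sigma$, $b$ and $m$ of $a$ by
\[\sigma^{1+\gamma}=\beta^{1+\gamma}+\frac{1-\beta^{1+\gamma}}{L_i}\int_a^1\chi_i(t)\frac{dt}t,\qquad b=\left(\frac\sigma\beta\right)^\gamma,\qquad m=\frac{\beta^{-\gamma}-\beta}{(1+\gamma)L_i}\,\chi_i.\]
On $\{a\le1\}$ replace the metric of $X$ by
\[\sigma^{-2}da^2+a^2d\varphi^2+b^2dx^2+g_{T^{n-3}}.\]
Near $a=0$ we have $\sigma=1$ and $b$ is constant. Near $a=1$ we have $\sigma=\beta$ and $b=1$. So the result is a smooth closed manifold $X_i$.

Let a prime denote the derivative with respect to radial arclength. Then
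\[a'=\sigma,\qquad a''=-\frac{\sigma m}{ab},\qquad ab'=-\gamma m.\]
The Ricci tensor vanishes in the directions of $T^{n-3}$. Its eigenvalues in the radial, $\varphi$- and $x$-directions are
\begin{align*}
-\frac{a''}a-\frac{b''}b&=(1-\gamma)\frac{\sigma m}{a^2b}+\frac{\gamma m'}{ab},\\
-\frac{a''}a-\frac{a'b'}{ab}&=(1+\gamma)\frac{\sigma m}{a^2b},\\
-\frac{(ab')'}{ab}&=\frac{\gamma m'}{ab}.
\end{align*}
They are nonnegative for $a\le1/2$, and they are $O(1/L_i)$ for $1/2\le a\le1$.

The metrics converge smoothly on $\{a>0\}$, and every point of $\{a\le a_0\}$ is within distance $a_0/\beta$ of $\{a=a_0\}$. Since the minimizing curves of $X$ can be approximated by curves avoiding $S=\{a=0\}$, this gives the upper bound on distances needed for $X_i\to X$. For the lower bound, note that $b\ge1$. So the metric of $X_i$ dominates the product of $T^{n-2}$ with a surface converging to $\Sigma$.

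Finally, the sum of the three eigenvalues gives
\[\int_{\{a\le1\}}s_{X_i}\,dH^n=4\pi H^{n-2}(S)\left(\int_0^1m\,\frac{da}a+\gamma\int_0^1dm\right)=4\pi\,\frac{\beta^{-\gamma}-\beta}{1+\gamma}\,H^{n-2}(S).\]
The scalar curvature tends to zero uniformly on $\{a_0\le a\le1\}$ for each $a_0>0$, and it is nonnegative near $S$. Hence this mass concentrates on $S$, uniformly by translation invariance. As $\gamma$ runs over $[0,1]$, the density takes every value from $4\pi(1-\beta)$ to $2\pi(\beta^{-1}-\beta)$.
\end{proof}

\begin{thebibliography}{ChC96}
\bibitem[AH18]{ah} \textsc{L. Ambrosio and S. Honda}, Local spectral convergence in $\mathrm{RCD}^*(K,N)$ spaces, Nonlinear Anal. 177 (2018), 1--23.
\bibitem[AS97]{as} \textsc{L. Ambrosio and H. M. Soner}, A measure theoretic approach to higher codimension mean curvature flows, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 27--49.
\bibitem[B16]{ba} \textsc{R. Bamler}, A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature, Math. Res. Lett. 23 (2016), 325--337.
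\bibitem[ChC96]{cc0} \textsc{J. Cheeger and T. H. Colding}, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996), 189--237.
\bibitem[ChC97]{cc1} \textsc{J. Cheeger and T. H. Colding}, On the structure of spaces with Ricci curvature bounded below, I, J. Differential Geom. 46 (1997), 406--480.
\bibitem[CJN21]{cjn} \textsc{J. Cheeger, W. Jiang and A. Naber}, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021), 407--538.
\bibitem[C96]{co} \textsc{T. H. Colding}, Shape of manifolds with positive Ricci curvature, Invent. Math. 124 (1996), 175--191.
\bibitem[CN13]{cn} \textsc{T. H. Colding and A. Naber}, Characterization of tangent cones of noncollapsed limits with lower Ricci curvature bounds and applications, Geom. Funct. Anal. 23 (2013), 134--148.
\bibitem[D02]{di} \textsc{Y. Ding}, Heat kernels and Green's functions on limit spaces, Comm. Anal. Geom. 10 (2002), 475--514.
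\bibitem[G14]{gr} \textsc{M. Gromov}, Dirac and Plateau billiards in domains with corners, Cent. Eur. J. Math. 12 (2014), 1109--1156.
\bibitem[H11]{ho11} \textsc{S. Honda}, Ricci curvature and convergence of Lipschitz functions, Comm. Anal. Geom. 19 (2011), 79--158.
\bibitem[H17]{ho17} \textsc{S. Honda}, Spectral convergence under bounded Ricci curvature, J. Funct. Anal. 273 (2017), 1577--1662.
\bibitem[H18]{ho} \textsc{S. Honda}, Elliptic PDEs on compact Ricci limit spaces and applications, Mem. Amer. Math. Soc. 253 (2018), no. 1211.
\bibitem[HP22]{hp} \textsc{S. Honda and Y. Peng}, A note on the topological stability theorem from RCD spaces to Riemannian manifolds, arXiv:2202.06500.
\bibitem[LP24]{lp} \textsc{N. Lebedeva and A. Petrunin}, Curvature tensor of smoothable Alexandrov spaces, Geom. Topol. 28 (2024), 3869--3907.
\bibitem[MS95]{ms} \textsc{P. Maheux and L. Saloff-Coste}, Analyse sur les boules d'un op\'erateur sous-elliptique, Math. Ann. 303 (1995), 713--740.
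\bibitem[Na20]{na} \textsc{A. Naber}, Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds, SIGMA 16 (2020), Paper 104.
\bibitem[Ni04]{ni} \textsc{L. Ni}, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004), 87--100.
\bibitem[P09]{pe} \textsc{A. Petrunin}, An upper bound for the curvature integral, St. Petersburg Math. J. 20 (2009), 255--265.
\bibitem[S22]{st} \textsc{D. Stern}, Scalar curvature and harmonic maps to $S^1$, J. Differential Geom. 122 (2022), 259--269.
\end{thebibliography}
\end{document}
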